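\documentclass[12pt,a4paper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ee}{\mathbf{e}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Character varieties of almost all two-bridge links]
{Irreducibility of $\SL_2$-character varieties and $L$-functions of almost all two-bridge links}
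\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the irreducible $\SL_2\C$-characters of almost every two-bridge knot or link form an irreducible variety, where links are ordered by their determinants. For almost every two-bridge knot, we show moreover that the monodromy group of this curve over the meridian trace contains the alternating group. It follows that the AJ conjecture holds for almost all two-bridge knots. It also follows that, for almost all two-bridge links, the Reidemeister torsion vanishes identically on no component of irreducible characters and the $L$-functions of universal deformations are non-zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The geometric component and the other components}
Let $M$ be the exterior of a hyperbolic link in $S^3$, and let $X^{\rm irr}(M)$ be the variety of characters of irreducible representations $\pi_1(M)\to\SL_2\C$. A component containing a lift of the holonomy is called \emph{geometric}. Hyperbolic geometry gives much information about such a component. For example, a generic representation on it is \emph{acyclic}, meaning that its twisted homology vanishes, so the Reidemeister torsion defines a non-zero rational function there \cite{Ben,MFP}. Geometry says very little about the other components.

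The work of B\'enard, Tange, Tran, and Ueki \cite{BTTU} shows that the difference matters. For $n\geq1$, the odd-twisted Whitehead link $W_{2n-1}$ has $n$ components of irreducible characters. They proved that the divisor of the torsion has multiplicity two on the geometric one. On each of the others, the torsion either has simple zeros or is identically zero. Accordingly, their theorem on the $L$-functions of universal deformations concerns the geometric component only.

The links $W_{2n-1}$ are two-bridge links, as are most links whose character varieties have been computed. We ask whether a typical two-bridge link has any non-geometric component, and we prove that it does not.

\subsection{Two-bridge links}
Call a pair of integers $(p,q)$ \emph{admissible} if $p\geq3$, $0<q<p$, $q$ is odd, and $\gcd(p,q)=1$. It determines the two-bridge link $\bb(p,q)$ of determinant $p$, which is a knot if $p$ is odd. By Schubert's classification, each two-bridge link of determinant at least $3$ arises, up to mirror image, from at least one and at most four admissible pairs \cite[Chapter 12]{BZ}.

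The number of admissible pairs with $p\leq T$ is of order $T^2$, for either parity of $p$. We say that a property holds for \emph{almost all} two-bridge links, or knots, if it fails for only $o(T^2)$ of the corresponding pairs.

The closure of $X^{\rm irr}$ is defined by one equation, the \emph{Riley polynomial}. It is a curve for a knot and a surface for a two-component link. It is reducible in infinitely many cases. Ohtsuki \cite{Oht} obtained extra components from symmetries, and Ohtsuki, Riley, and Sakuma \cite{ORS} obtained arbitrarily many from epimorphisms between link groups.

Irreducibility has been proved in special families. These include the hyperbolic knots $\bb(p,3)$ \cite{Bur} and the hyperbolic double twist knots $J(k,l)$ with $k\neq l$ \cite{MPvL}; the components for double twist links are determined in \cite{PT}. For prime $p$, Huynh, L\^e, and Tran proved irreducibility over $\Q$, and over $\C$ under a further condition on $q$ \cite[Appendix]{LT}. To our knowledge, all families treated so far have density zero. Our main result is the following.

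\begin{theorem}\label{thm:main}
For almost every two-bridge link $\bb(p,q)$, the Riley polynomial is irreducible over $\C$. Thus $X^{\rm irr}(S^3-\bb(p,q))$ is irreducible, and every irreducible character lies on the geometric component.
\end{theorem}

We also obtain a bound for each determinant separately. When $p$ is prime, the sum below is empty.

\begin{theorem}\label{thm:fixed}
There is an absolute constant $C$ with the following property. For every $p\geq 3$, the number of admissible pairs $(p,q)$ whose Riley polynomial is reducible over $\Q$ is at most
\[
C\,p\sum_{d\mid p,\ 2<d<p}d^{-1/100}.
\]
\end{theorem}

\subsection{Galois groups and trace fields}
For a knot $\bb(p,q)$, the trace $x$ of a meridian presents the character curve as a branched cover of the line of degree $(p-1)/2$. Theorem \ref{thm:main} says that its monodromy is almost always transitive. In fact it is almost always alternating or symmetric.

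\begin{theorem}\label{thm:galois}
For almost every two-bridge knot $\bb(p,q)$, the Galois group of the Riley polynomial over $\C(x)$ contains the alternating group of degree $(p-1)/2$.
\end{theorem}

We write $\varphi$ for Euler's function.

\begin{corollary}\label{cor:trace}
For almost every two-bridge knot $K=\bb(p,q)$, and for all $N$ sufficiently large in terms of $K$, the invariant trace field of the hyperbolic orbifold with cone angle $2\pi/N$ along $K$ has degree $(p-1)\varphi(N)/4$ over $\Q$.
\end{corollary}

\subsection{The AJ conjecture}
Garoufalidis's AJ conjecture predicts that the classical limit of the recurrence polynomial of the colored Jones function of a knot is its $A$-polynomial, up to a factor depending only on the meridian variable. Counterexamples among Whitehead doubles have recently been announced \cite{LLS}. On the other hand, L\^e and Tran \cite[Theorem 2]{LT} proved the conjecture for every hyperbolic two-bridge knot whose character variety has exactly two components, counting the abelian one. L\^e and Zhang \cite{LZ} proved it for all two-bridge knots of prime determinant. Theorem \ref{thm:main} verifies the hypothesis of L\^e and Tran on a set of density one.

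\begin{corollary}\label{cor:AJ}
The AJ conjecture holds for almost all two-bridge knots.
\end{corollary}

\subsection{$L$-functions}
Let $\pi$ be the group of a two-bridge link, and let $\mathcal O$ be a complete discrete valuation ring of characteristic zero whose residue field has odd characteristic. In \cite{KMTT} and \cite[Section 5]{BTTU}, one studies universal deformations $\boldsymbol\rho$ of absolutely irreducible residual representations of $\pi$. These are defined over $\mathcal O[\![x-A]\!]$ for a knot and over $\mathcal O[\![x-A,y-B]\!]$ for a two-component link, where $x$ and $y$ are the meridian traces.

The \emph{$L$-function} $L_{\boldsymbol\rho}$ is the order of the module $H_1(\pi,\boldsymbol\rho)$. The first question about it, which goes back to Mazur \cite{Maz}, is whether this module is torsion, that is, whether $L_{\boldsymbol\rho}\neq0$. For almost all two-bridge links, we answer it for all these deformations at once.

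\begin{corollary}\label{cor:L}
Almost every two-bridge link has the following properties.

{\rm (1)} The non-acyclic characters form a proper closed subset of the irreducible variety $X^{\rm irr}$. In particular, they are finite in number if the link is a knot.

{\rm (2)} For every $\mathcal O$ and every universal deformation $\boldsymbol\rho$ as above, $H_1(\pi,\boldsymbol\rho)$ is a torsion module and $L_{\boldsymbol\rho}\neq0$.
\end{corollary}

\subsection{A remark on the method}
At $x=0$, the irreducible representations are binary dihedral, and the Riley polynomial splits into cyclotomic pieces indexed by the divisors $d>2$ of $p$. This specialization is classical \cite{Bur}, and it is the basis of the result for prime $p$ in \cite{LT}. Deformations of dihedral representations were also studied in \cite{HK}.

For composite $p$, we must show that the different pieces belong to the same factor. We compute the tangent to the character variety at each dihedral character as a sum of Dedekind type. A factorization forces one of these sums to be an algebraic integer. If the corresponding divisor $d$ is large, we show that this can happen only when $q/2p$ has unusual Diophantine properties. If $d$ is bounded, the factor belongs to a finite list, and we treat it through the action of $\PSL_2\Z$ on representations over finite fields.

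\begin{remark}
Our proof gives no explicit rate in Theorem \ref{thm:main}, and it does not apply to the ordering by crossing number. It does not determine the multiplicities of the zeros of the torsion on the geometric component.
\end{remark}

\subsection*{Organization of the paper}
Section \ref{sec:pre} collects standard facts. In Section \ref{sec:dih}, we compute the tangents at the dihedral characters and obtain the integrality condition. Section \ref{sec:large} shows that this condition rarely holds and proves Theorem \ref{thm:fixed}. In Section \ref{sec:small}, we treat factors of bounded degree and prove Theorem \ref{thm:main} and Corollary \ref{cor:AJ}. Section \ref{sec:gal} concerns Galois groups, and Section \ref{sec:L} concerns $L$-functions.

\section{Preliminaries}\label{sec:pre}
We write $\|y\|$ for the distance from a real number $y$ to $\Z$, and we put $\ee(y)=\exp(2\pi\sqrt{-1}\,y)$. For an admissible pair $(p,q)$, we put
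\[
\theta=\frac{q}{2p},\qquad \varepsilon_k=\operatorname{sgn}\sin(2\pi k\theta)\quad(k\in\Z).
\]
The fraction $\theta$ is in lowest terms. We have $\varepsilon_{k+p}=-\varepsilon_k$. Moreover, $\varepsilon_k=0$ if $p\mid k$, and $\varepsilon_k=(-1)^{\lfloor kq/p\rfloor}$ otherwise.

\subsection{Riley polynomials}\label{ss:riley}
Let $g_k$ stand for $g_1$ if $k$ is odd and for $g_2$ if $k$ is even. The group of $\bb(p,q)$ has the presentation
\begin{equation}\label{eq:pres}
\pi=\langle g_1,g_2\mid g_2w=wg_p\rangle,\qquad
w=g_1^{\varepsilon_1}g_2^{\varepsilon_2}\cdots g_{p-1}^{\varepsilon_{p-1}},
\end{equation}
where $g_1,g_2$ are meridians. We use the coordinates $x=\Tr g_1$, $y=\Tr g_2$, and $z=\Tr g_1g_2$. For a knot we always have $y=x$.

We use the following standard fact; see \cite{Ril,Le} for knots and \cite{RilH,LTlink} for links. There is a polynomial $\Psi_{p,q}$, in $\Z[x,z]$ for odd $p$ and in $\Z[x,y,z]$ for even $p$, such that
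\begin{itemize}
\item $\Psi_{p,q}$ is monic of degree $\lfloor (p-1)/2\rfloor$ in $z$;
\item an irreducible pair of matrices in $\SL_2\C$, with equal traces if $p$ is odd, satisfies the relation in \eqref{eq:pres} if and only if $\Psi_{p,q}$ vanishes at its traces.
\end{itemize}
This is the Riley polynomial. Its factors will always be taken monic in $z$. A pair with $x=y$ is reducible exactly when $z=2$ or $z=x^2-2$.

The link $\bb(p,q)$ is hyperbolic unless $q\equiv\pm1 \pmod p$ \cite{Men}. Hence almost all two-bridge links are hyperbolic.

\subsection{Slopes on the bridge sphere}\label{ss:slopes}
We refer to \cite{ORS,LS} for the following description. Let $\Sigma$ be the four-punctured sphere, and let $\alpha_r$ be the simple loop of slope $r\in\Q\cup\{\infty\}$. The group $\PSL_2\Z$ acts on $\Sigma$ by mapping classes, and it permutes the slopes in the usual way.

The quotient $\pi_1(\Sigma)/\langle\!\langle\alpha_\infty\rangle\!\rangle$ is free on $g_1,g_2$. In this quotient, up to conjugation and inversion, each loop around a puncture is $g_1$ or $g_2$, the loops $\alpha_0$ and $\alpha_1$ are $g_1g_2$ and $g_1g_2^{-1}$, and $\alpha_{q/p}$ is the relator of \eqref{eq:pres}.

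\subsection{Two counting lemmas}

\begin{lemma}\label{lem:count}
Fix $p$ and an integer $k$ not divisible by $2p$. For every $\sigma>0$, at most $4p\sigma$ admissible values of $q$ satisfy $\|k\theta\|\leq\sigma$. Consequently, $\sum_q\|k\theta\|^{-\lambda}\ll_\lambda p$ for $0<\lambda<1$.
\end{lemma}

\begin{proof}
Write $k/2p=k'/n'$ in lowest terms, so that $n'>1$. For admissible $q$, the residue of $k'q$ modulo $n'$ is non-zero. At most $2\sigma n'$ non-zero residues $a$ satisfy $\|a/n'\|\leq\sigma$, and each comes from $2p/n'$ classes of $q$ modulo $2p$. The second assertion follows by summing over dyadic ranges of $\|k\theta\|$.
\end{proof}

The next lemma is well known (cf.\ \cite{Vee}).

\begin{lemma}\label{lem:cusp}
Let $\Gamma$ be a subgroup of finite index in $\PSL_2\Z$, and let $\mathfrak a\subset\Q\cup\{\infty\}$ be a cusp of $\Gamma$ of width $w$. Among the primitive vectors $(q,p)\in\Z^2$ of length at most $T$, the proportion with $q/p\in\mathfrak a$ tends to $w/[\PSL_2\Z:\Gamma]$ as $T\to\infty$.
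\end{lemma}

\begin{proof}
The sum of $(w(p^2+q^2))^{-s}$ over $q/p\in\mathfrak a$ is the Eisenstein series of the cusp $\mathfrak a$, evaluated at $\sqrt{-1}$. Its only singularity in $\operatorname{Re}s\geq1$ is a simple pole at $s=1$, whose residue is the inverse of the covolume of $\Gamma$ \cite[Chapter 6]{Iwa}. Apply the Wiener--Ikehara theorem to $\Gamma$ and to $\PSL_2\Z$.
\end{proof}

\section{The dihedral characters}\label{sec:dih}
In this section we fix an admissible pair $(p,q)$ and restrict to $x=y$. We put $t=x^2$.

\subsection{The tangents at the dihedral characters}
We shall use the triangle wave
\begin{equation}\label{eq:f}
f(y)=1-4\|y\|=\sum_{m\ {\rm odd}}\frac{4}{\pi^2m^2}\,\ee(my).
\end{equation}
It satisfies $f(y+\frac12)=-f(y)$. Its slopes are $\pm4$, and its corners are the points of $\frac12\Z$.

\begin{proposition}\label{prop:tangent}
The restriction of $\Psi_{p,q}$ to $x=y$ is a polynomial $\Phi=\Phi_{p,q}\in\Z[t,z]$, and
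\[
\Phi(t,z)=\prod_{\{\zeta,\zeta^{-1}\}}\bigl(z-z_\zeta(t)\bigr).
\]
Here $\zeta$ runs over the $p$-th roots of unity other than $\pm1$, and $z_\zeta=z_{\zeta^{-1}}\in\Q(\zeta)[\![t]\!]$ satisfies $z_\zeta(0)=-\zeta-\zeta^{-1}$ and
\begin{equation}\label{eq:tangent}
\frac{4\,z_\zeta'(0)}{\zeta-\zeta^{-1}}=\frac{2}{\zeta-1}+\sum_{k=0}^{p-1}f(k\theta)\,\zeta^k .
\end{equation}
\end{proposition}

\begin{proof}
For $\xi\neq0,\pm1$, put
\[
D=\begin{pmatrix}\xi&0\\0&\xi^{-1}\end{pmatrix},\qquad
R_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad R_2=R_1D,
\]
and let $R_k$ depend only on the parity of $k$. These matrices $R_k$ are involutions. For small $\kappa$, put $u=\kappa^2$, choose $c$ with $c^2(u-1)=1$, and set $g_k=c(R_k+\kappa I)$. This is an irreducible pair in $\SL_2\C$, with
\begin{equation}\label{eq:tz}
t=\frac{4u}{u-1},\qquad z=\frac{\xi+\xi^{-1}+2u}{u-1}.
\end{equation}

For $\varepsilon=\pm1$, we have $g_k^{\varepsilon}=\varepsilon c\,(I+\varepsilon\kappa R_k)R_k$. Put $N_k=D^{k-1}R_1$. Then $N_0=R_2$, and $N_k$ is the conjugate of $R_k$ by $R_1\cdots R_{k-1}$ for $k\geq1$. Hence $w$ is a non-zero scalar multiple of $MR_1\cdots R_{p-1}$, where
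\[
M=(I+\varepsilon_1\kappa N_1)\cdots(I+\varepsilon_{p-1}\kappa N_{p-1}).
\]
The relation $g_2w=wg_p$ is therefore equivalent to
\begin{equation}\label{eq:rel}
N_0M=MN_p.
\end{equation}

For $\kappa=0$, this says that $\xi^p=1$. We obtain $\lfloor(p-1)/2\rfloor$ distinct roots $-\zeta-\zeta^{-1}$ of $\Psi_{p,q}$ at $x=y=0$. By the degree, these are all the roots, and they are simple. They extend uniquely to convergent power series in $x$ with coefficients in $\Q(\zeta)$. Replacing $(g_1,g_2)$ by $(-g_1,-g_2)$ preserves the relation and $z$, so these series are even in $x$. It remains to prove \eqref{eq:tangent}.

Since $\zeta\neq\pm1$, the root $z_\zeta(t)$ corresponds under \eqref{eq:tz} to an analytic function $\xi(u)$ with $\xi(0)=\zeta$. The $(1,2)$-entry of \eqref{eq:rel} gives $\xi^pM_{11}=M_{22}$. The matrices $N_k$ are antidiagonal and $N_iN_j=D^{i-j}$, so
\[
M_{11}=1+uQ(\xi^{-1})+O(u^2),\qquad M_{22}=1+uQ(\xi)+O(u^2),
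\]
where $Q(\xi)=\sum_{0<i<j<p}\varepsilon_i\varepsilon_j\xi^{j-i}$. We differentiate at $u=0$ and use $\zeta^p=1$, $\varepsilon_p=0$, and $\varepsilon_{i+p}=-\varepsilon_i$. This gives
\[
p\,\frac{\xi'(0)}{\zeta}=Q(\zeta)-Q(\zeta^{-1})=\sum_{k=1}^{p-1}\zeta^k\sum_{i=1}^{p-1}\varepsilon_i\varepsilon_{i+k}.
\]
The inner sum is half of the same sum over all $i$ modulo $2p$. Choose $h\equiv kq\pmod{2p}$ with $0<|h|<p$. Substituting $j=iq$ modulo $2p$, we find that the inner sum equals
\[
\sum_{j=1}^{p-1}\operatorname{sgn}\sin\frac{\pi(j+h)}{p}=(p-1-|h|)-(|h|-1)=p\,f(k\theta).
\]
Thus $\xi'(0)/\zeta=\sum_{k=1}^{p-1}f(k\theta)\zeta^k$. Finally, \eqref{eq:tz} gives
\[
4z_\zeta'(0)=2+\zeta+\zeta^{-1}+(\zeta-\zeta^{-1})\,\xi'(0)/\zeta .
\]
Since $(2+\zeta+\zeta^{-1})/(\zeta-\zeta^{-1})=1+2/(\zeta-1)$ and $f(0)=1$, we obtain \eqref{eq:tangent}.
\end{proof}

\begin{example}
For the Whitehead link $\bb(8,3)$ and $\zeta=\sqrt{-1}$, the sum in \eqref{eq:tangent} is $1+2\sqrt{-1}$, so $z_\zeta'(0)=-1/2$. This agrees with the polynomial $z^3-2z-t(z-1)^2$ obtained by putting $x=y$ in \cite[Section 3.1]{BTTU}.
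\end{example}

\subsection{An integrality condition}
Let $g$ be a non-constant factor of $\Phi$ over $\Q$. By Gauss's lemma, $g\in\Z[t,z]$. The set of $\zeta$ for which $z_\zeta$ is a root of $g$ is stable under Galois conjugation. Hence it consists of all roots of unity whose orders lie in some set $\cB(g)$ of divisors $d>2$ of $p$.

For a divisor $d>2$ of $p$ and a primitive $d$-th root of unity $\zeta$, we put
\[
\Xi_d=\frac{d\,z_\zeta'(0)}{\zeta-\zeta^{-1}}\in\Q(\zeta).
\]
Changing $\zeta$ replaces $\Xi_d$ by a Galois conjugate.

\begin{lemma}\label{lem:int}
If $d$ is the largest element of $\cB(g)$, then $\Xi_d\in\Z[\zeta]$.
\end{lemma}

\begin{proof}
Let $g_t$ and $g_z$ be the partial derivatives of $g$ at $(0,z_\zeta(0))$. They are algebraic integers, and $z_\zeta'(0)=-g_t/g_z$. We have $\zeta+\zeta^{-1}-\eta-\eta^{-1}=\zeta^{-1}(\zeta-\eta)(\zeta-\eta^{-1})$. Hence, up to a unit,
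\[
(\zeta-\zeta^{-1})\,g_z=\prod_\eta(\zeta-\eta),
\]
where $\eta\neq\zeta$ runs over the roots of unity with order in $\cB(g)$.

The number $\zeta-\eta$ is a unit unless the order of $\eta/\zeta$ is a power of a prime $\ell$. In that case the orders of $\eta$ and $\zeta$ have the same prime-to-$\ell$ part. Since $d$ is the largest element of $\cB(g)$, it follows that $\eta^d=1$. Therefore $(\zeta-\zeta^{-1})g_z$ divides
\[
\prod_{\eta^d=1,\ \eta\neq\zeta}(\zeta-\eta)=d\,\zeta^{-1}
\]
in the ring of algebraic integers, and $\Xi_d$ is an algebraic integer.
\end{proof}

Among the irreducible factors of $\Phi$, only one has $p\in\cB(g)$. We thus obtain the following test.

\begin{proposition}\label{prop:test}
If $\Phi$ is reducible over $\Q$, then there is a divisor $d$ of $p$ with $2<d<p$ such that $\Xi_d$ is an algebraic integer and $\Phi$ has a non-constant factor over $\Q$ of degree at most $d^2$ in $z$.
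\end{proposition}

\begin{proof}
Take an irreducible factor $g$ with $p\notin\cB(g)$, and let $d=\max\cB(g)$. Then $\deg_zg=\sum_{d'\in\cB(g)}\varphi(d')/2\leq d^2$, and Lemma \ref{lem:int} applies.
\end{proof}

\subsection{Absolute irreducibility}

\begin{lemma}\label{lem:abs}
{\rm (1)} If $\Phi$ is irreducible over a subfield of $\C$, then so is $\Psi_{p,q}$.

{\rm (2)} If $\Phi$ is irreducible over $\Q$ and $p$ has two distinct odd prime factors, then $\Phi$ is irreducible over $\C$.
\end{lemma}

\begin{proof}
(1) A factor of $\Psi_{p,q}$ keeps its degree in $z$ when restricted to $x=y$. The restriction is a product of some of the terms $z-z_\zeta(x^2)$. Hence it is a polynomial in $t$ and $z$ that divides $\Phi$.

(2) The irreducible factors of $\Phi$ over $\C$ are products of terms $z-z_\zeta(t)$, so they are defined over the $p$-th cyclotomic field. The Galois group $(\Z/p)^\times$ permutes them transitively. Since this group is abelian, all the factors have the same stabilizer $H$.

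Let $\ell$ be an odd prime factor of $p$. The kernel of $(\Z/p)^\times\to(\Z/\ell)^\times$ fixes $z_\zeta$ for $\zeta$ of order $\ell$, so it is contained in $H$. The kernels for two different primes generate $(\Z/p)^\times$. Hence there is only one factor.
\end{proof}

\section{Large divisors}\label{sec:large}
This section proves the main estimate.

\begin{proposition}\label{prop:large}
Let $d\geq3$, $n\geq2$, and $p=nd$. The number of admissible $q$ for which $\Xi_d$ is an algebraic integer is $O(p\,d^{-1/100})$, with an absolute implied constant.
\end{proposition}

All implied constants in this section are absolute. The assertion is trivial for bounded $d$, so we assume that $d$ is sufficiently large. We put
\[
\Lambda=d^{1/100},\qquad N=\Bigl\lfloor\frac{d}{3\Lambda}\Bigr\rfloor,\qquad
J_0=\lfloor\Lambda^5\rfloor,\qquad \nu=\frac1{NJ_0}\asymp\frac1{d\Lambda^4}.
\]
Let $r$ be the number of subsets of the set of prime factors of $d$. Then $r$ is even, and $r\leq\Lambda$ by the divisor bound.

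\subsection{A piecewise linear function}
Define
\[
F(y)=\sum_{j=0}^{n-1}f(y+jd\theta).
\]
Since $nd\theta=q/2$ and $q$ is odd, \eqref{eq:f} gives
\begin{gather}
F(y+d\theta)=F(y)-2f(y),\label{eq:cocycle}\\
F(y)=\sum_{m\ {\rm odd}}\frac{8}{\pi^2m^2}\cdot\frac{\ee(my)}{1-\ee(md\theta)}.\label{eq:fourier}
\end{gather}
By \eqref{eq:tangent} and the identity $\sum_{a=0}^{d-1}a\zeta^a=d/(\zeta-1)$, we have
\begin{equation}\label{eq:gamma}
\Xi_d=\sum_{a=0}^{d-1}\gamma_a\zeta^a,\qquad \gamma_a=\frac a2+\frac d4F(a\theta).
\end{equation}

\begin{lemma}\label{lem:window}
There are distinct integers $b_1=0,b_2,\dots,b_r$ in $[0,d)$ and signs $\chi_1,\dots,\chi_r$, depending only on $d$, with the following property. Put
\[
G(y)=\sum_{i=1}^r\chi_i\Bigl(\frac{b_i}{2}+\frac d4F(y+b_i\theta)\Bigr).
\]
If $\Xi_d\in\Z[\zeta]$, then $G(a\theta)\in\Z$ for all integers $0\leq a<3N$.
\end{lemma}

\begin{proof}
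For a set $S$ of prime factors of $d$, put $h_S=\sum_{\ell\in S}d/\ell$. These $r$ integers are distinct modulo $d$, because $h_S/d$ has denominator $\prod_{\ell\in S}\ell$.

Suppose that $\Xi_d\in\Z[\zeta]$. Then $\sum\gamma_aY^a$ agrees with some integer polynomial at every primitive $d$-th root of unity. The product $\prod_{\ell\mid d}(1-Y^{-d/\ell})$, taken over primes $\ell$, vanishes at every other $d$-th root of unity. Hence its product with $\sum\gamma_aY^a$ has integer coefficients in $\Q[Y]/(Y^d-1)$. That is,
\begin{equation}\label{eq:mixed}
\sum_S(-1)^{|S|}\gamma_{a+h_S}\in\Z\qquad(a\in\Z),
\end{equation}
where the indices are reduced to $[0,d)$.

Two cyclically consecutive residues $h_S$ are at distance at least $d/r$. After a common translation, the residues therefore have representatives $b_1=0,b_2,\dots,b_r$ in $[0,d-d/r]$. Let $\chi_i$ be the corresponding signs $(-1)^{|S|}$, whose sum is zero. For $0\leq a<3N\leq d/r$, all the integers $a+b_i$ lie in $[0,d)$. Thus $G(a\theta)=\sum_i\chi_i\gamma_{a+b_i}$ by \eqref{eq:gamma}, and this is an integer by \eqref{eq:mixed}.
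\end{proof}

\subsection{Diophantine conditions}
We call $q$ \emph{regular} if the following four conditions hold.
\begin{itemize}
\item[(R1)] $\|k\theta\|>\nu$ for all integers $0<k<N$.
\item[(R2)] $\|2(b_i+jd)\theta\|>\Lambda^{-7}$ for $1\leq i\leq r$ and $0\leq j<\min(n,J_0)$, unless $(i,j)=(1,0)$.
\item[(R3)] $\|(m+2sd)\theta\|>\Lambda^{-22}$ for all integers $|m|\leq\Lambda^{15}$ and $|s|\leq\Lambda^6$, unless $m=0$ and $n\mid s$.
\item[(R4)] $\displaystyle\sum_{m>0,\ m\ {\rm odd}}\frac{\min(1,m\nu)}{m^2\,\|md\theta\|}\leq\Lambda^2\nu$.
\end{itemize}

\begin{lemma}\label{lem:regular}
All but $O(p/\Lambda)$ admissible values of $q$ are regular.
\end{lemma}

\begin{proof}
None of the integers multiplying $\theta$ in these conditions is divisible by $2p=2nd$. This is clear in (R1) and (R4). In (R2), we have $0<b_i+jd<p$. In (R3), divisibility would give $d\mid m$, hence $m=0$ and $n\mid s$.

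By Lemma \ref{lem:count}, the numbers of $q$ violating (R1), (R2), and (R3) are respectively
\[
O(pN\nu),\qquad O(p\Lambda^{6}\Lambda^{-7}),\qquad O(p\Lambda^{21}\Lambda^{-22}).
\]
Each is $O(p/\Lambda)$.

Let $V(q)$ be the sum in (R4), and put $\lambda=199/200$. The function $v\mapsto v^\lambda$ is subadditive, so Lemma \ref{lem:count} gives
\[
\sum_qV(q)^\lambda\ll p\sum_{m\geq1}\Bigl(\frac{\min(1,m\nu)}{m^2}\Bigr)^{\lambda}\ll p\,\nu^{2\lambda-1}.
\]
Hence (R4) fails for $O(p\,\nu^{\lambda-1}\Lambda^{-2\lambda})$ values of $q$. Since $\nu^{-1}\leq\Lambda^{104}$, this is also $O(p/\Lambda)$.
\end{proof}

\subsection{Non-integrality}
The function $G$ is a sum of $rn$ triangle waves, and $n$ may be much larger than $d$. We first replace it by a sum of at most $\Lambda^6$ waves. We then show that such a sum cannot be close to an integer at $N$ consecutive multiples of $\theta$.

\begin{proof}[Proof of Proposition \ref{prop:large}]
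By Lemma \ref{lem:regular}, it suffices to derive a contradiction from the assumption that $q$ is regular and $\Xi_d\in\Z[\zeta]$.

\medskip\noindent\textbf{Step 1.}
We construct a piecewise linear function $H$ of period $1$ such that
\begin{equation}\label{eq:near}
\|H(a\theta)\|\ll\Lambda^{-1}\qquad(N\leq a<2N).
\end{equation}
If $n\leq J_0$, we take $H=G$, and \eqref{eq:near} follows from Lemma \ref{lem:window}.

Suppose that $n>J_0$. We apply the pigeonhole principle to the points $(a+jd)\theta$ with $0\leq a<N$ and $0\leq j\leq J_0$. This gives integers $(\delta,J)\neq(0,0)$ with
\[
|\delta|<N,\qquad 0\leq J\leq J_0,\qquad \|(\delta+Jd)\theta\|\leq\nu.
\]
By (R1), we have $J\geq1$. Using \eqref{eq:cocycle}, we put
\[
H(y)=G(y)-G(y+Jd\theta)=\frac d2\sum_{i=1}^r\sum_{j=0}^{J-1}\chi_i\,f\bigl(y+(b_i+jd)\theta\bigr).
\]
There is $\nu'$ with $|\nu'|\leq\nu$ such that $H(a\theta)=G(a\theta)-G((a-\delta)\theta+\nu')$. By \eqref{eq:fourier} and (R4), we have
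\[
|G(y+\nu')-G(y)|\ll rd\,\Lambda^2\nu\ll\Lambda^{-1}
\]
for every $y$. If $N\leq a<2N$, then both $G(a\theta)$ and $G((a-\delta)\theta)$ are integers by Lemma \ref{lem:window}. This proves \eqref{eq:near}.

\medskip\noindent\textbf{Step 2.}
We examine the corner of $H$ at $0$. If $n\leq J_0$, then $H$ is, up to a constant, a sum of an even number $rn$ of waves with slopes $\pm d$. If $n>J_0$, it is a sum of $rJ$ waves with slopes $\pm2d$. In both cases every slope of $H$ has the form $2sd$, where $s$ is an integer and $|s|\leq\Lambda^6$.

Put $\eta=\Lambda^{-7}/2$. By (R2), only the wave with $(i,j)=(1,0)$ has a corner in $[-\eta,\eta]$, and that corner is at $0$. Thus $H$ is affine on $[-\eta,0]$ and on $[0,\eta]$. The two values of $s$ differ by $1$ if $n\leq J_0$, and by $2$ if $n>J_0$. Since $n\geq2$ and $J_0\geq2$, they are not both divisible by $n$.

We therefore have an interval $I$ of length $\eta$ on which $H(y)=2sdy+c$, with $n\nmid s$. By \eqref{eq:near},
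\begin{equation}\label{eq:phase}
\ee(2sda\theta)=\ee(-c)+O(\Lambda^{-1})\qquad\text{if } N\leq a<2N \text{ and } a\theta\in I+\Z .
\end{equation}

\medskip\noindent\textbf{Step 3.}
Let $\psi\geq0$ be the symmetric tent function on $I$ with integral $1$, extended by zero and then with period $1$. Its Fourier coefficients satisfy $\widehat\psi(0)=1$ and $|\widehat\psi(m)|\leq\min(1,(\eta m)^{-2})$. For $s'\in\{0,s\}$, put
\[
S(s')=\frac1N\sum_{a=N}^{2N-1}\psi(a\theta)\,\ee(2s'da\theta)
=\sum_{m\in\Z}\widehat\psi(m)\,\frac1N\sum_{a=N}^{2N-1}\ee\bigl(a(m+2s'd)\theta\bigr).
\]
The terms with $|m|>\Lambda^{15}$ contribute $O(\eta^{-2}\Lambda^{-15})=O(\Lambda^{-1})$. By (R3) and the bound for a geometric sum, each remaining term is $O(\Lambda^{22}/N)$, except for the term with $m=s'=0$. These terms contribute $O(\Lambda^{37}/N)=O(\Lambda^{-1})$ in total. Hence
\[
S(0)=1+O(\Lambda^{-1}),\qquad S(s)=O(\Lambda^{-1}).
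\]
On the other hand, \eqref{eq:phase} and $\psi\geq0$ give $|S(s)|=S(0)(1+O(\Lambda^{-1}))$. This is a contradiction when $d$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Suppose that $\Psi_{p,q}$ is reducible over $\Q$. By Lemma \ref{lem:abs}\,(1) and Proposition \ref{prop:test}, $\Xi_d$ is an algebraic integer for some $d\mid p$ with $2<d<p$. Sum the bound of Proposition \ref{prop:large} over these $d$.
\end{proof}

\section{Factors of bounded degree}\label{sec:small}

\subsection{Finiteness}

\begin{lemma}\label{lem:finite}
For each $E$, only finitely many $g\in\Z[t,z]$ that are monic of degree at most $E$ in $z$ divide some $\Phi_{p,q}$.
\end{lemma}

\begin{proof}
Consider a pair $(g_1,g_2)$ in $\SL_2\C$ with $x=y$ and $|t|=5$. Both matrices are loxodromic, with translation lengths bounded below. By \eqref{eq:tz}, the complex distance $\delta$ between their axes satisfies $\cosh\delta=\pm(2z-t)/(t-4)$. Hence the axes are far apart when $|z|$ is large. By the ping-pong lemma, there is an absolute constant $C_0$ such that the pair freely generates a free group whenever $|z|>C_0$.

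The relator of \eqref{eq:pres} is a non-trivial reduced word. Thus, for $|t|=5$, all roots of all the polynomials $\Phi_{p,q}(t,\cdot)$ lie in $|z|\leq C_0$. The coefficients of $g$ as a polynomial in $z$ are therefore elements of $\Z[t]$ bounded by $(1+C_0)^E$ on the circle $|t|=5$. By Cauchy's estimates, there are only finitely many such elements.
\end{proof}

\subsection{A fixed factor is rare}

\begin{proposition}\label{prop:fixedfactor}
Let $g\in\Z[t,z]$ be monic of positive degree in $z$. The number of admissible pairs with $p\leq T$ and $g\mid\Phi_{p,q}$ is $o(T^2)$.
\end{proposition}

\begin{proof}
We may assume that $g$ divides some $\Phi_{p,q}$. Then $g(0,\pm2)\neq0$, so $g(t,2)$ and $g(t,t-2)$ are non-zero polynomials. Choose an integer $t_0>4$ at which neither vanishes, and choose a root $z_0$ of $g(t_0,z)$.

There is an absolutely irreducible representation $\rho_0$ of the free group $\langle g_1,g_2\rangle$, defined over a number field, with $x=y=\sqrt{t_0}$ and $z=z_0$. The traces of $g_1g_2$ and $g_1g_2^{-1}$ add up to $t_0>4$, so one of these two elements has infinite order under $\rho_0$. We regard $\rho_0$ as a representation of $\pi_1(\Sigma)$, as in Subsection \ref{ss:slopes}. If $g\mid\Phi_{p,q}$, then $\rho_0(\alpha_{q/p})=I$.

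Fix a positive integer $K$. Reducing $\rho_0$ modulo a prime outside a finite set, we obtain an absolutely irreducible representation $\rho$ over a finite field $\F$ such that $\rho(\alpha_0)$ or $\rho(\alpha_1)$ has order at least $K^3$ in $\PSL_2\F$. Let $\Omega$ be the orbit of the character of $\rho$ under $\PSL_2\Z$. It is finite. All its elements are characters of absolutely irreducible representations, with one and the same trace at every puncture. Let $\Omega_0\subset\Omega$ consist of the characters of those representations that kill $\alpha_\infty$. We claim that
\begin{equation}\label{eq:ratio}
|\Omega_0|/|\Omega|\leq3/K.
\end{equation}

Let $\rho'$ represent an element of $\Omega_0$, and let $i\in\{0,1\}$. The $k$-th power of the Dehn twist along $\alpha_i$ conjugates the representation on one side of $\alpha_i$ by $\rho'(\alpha_i)^k$. The loop $\alpha_\infty$ surrounds one puncture from each side. Hence the twisted representation kills $\alpha_\infty$ only if $\rho'(g_1g_2^{\pm1})^k$ commutes with one of $\rho'(g_1),\rho'(g_2)$, where $g_1g_2^{\pm1}$ represents $\alpha_i$. It then commutes with both, so it equals $\pm I$. Thus the length of the orbit of $\rho'$ under this twist is at least the order of $\rho'(\alpha_i)$ in $\PSL_2\F$. In particular, $|\Omega|\geq K^3$.

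An element of $\Omega_0$ is a character of $\langle g_1,g_2\rangle$ with prescribed $x$ and $y$, so it is determined by the trace of $\alpha_0$. The twist along $\alpha_0$ preserves this trace. Hence distinct elements of $\Omega_0$ have disjoint orbits under that twist. At most $2K^2$ traces belong to elements of order at most $K$ in $\PSL_2\F$. Therefore $|\Omega_0|\leq2K^2+|\Omega|/K$, which proves \eqref{eq:ratio}.

Let $\Gamma\subset\PSL_2\Z$ be the stabilizer of the character of $\rho$. It has index $|\Omega|$. Its cusps correspond to the orbits in $\Omega$ of the stabilizer of $\infty$, and their widths are the lengths of these orbits. Hence the slopes $r$ with $\rho(\alpha_r)=I$ form a union of cusps of total width $|\Omega_0|$. By Lemma \ref{lem:cusp} and \eqref{eq:ratio}, they have density at most $3/K$. This set contains every $q/p$ with $g\mid\Phi_{p,q}$, and $K$ was arbitrary.
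\end{proof}

\subsection{Irreducibility for almost all links}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $E\geq3$. If $\Phi_{p,q}$ is reducible over $\Q$, let $d$ be a divisor given by Proposition \ref{prop:test}. By Proposition \ref{prop:large}, the number of such pairs with $p\leq T$ and $d>E$ is
\[
\ll\sum_{d>E}d^{-1/100}\sum_{p\leq T,\ d\mid p}p\ \ll\ T^2\sum_{d>E}d^{-101/100}\ \ll\ T^2E^{-1/100}.
\]
If $d\leq E$, then $\Phi_{p,q}$ has a non-constant factor of degree at most $E^2$ in $z$. By Lemma \ref{lem:finite} and Proposition \ref{prop:fixedfactor}, this happens for $o(T^2)$ pairs. Letting first $T$ and then $E$ tend to infinity, we see that $\Phi_{p,q}$ is irreducible over $\Q$ for almost all pairs.

The integers with fewer than two distinct odd prime factors have density zero. By Lemma \ref{lem:abs}, both $\Phi_{p,q}$ and $\Psi_{p,q}$ are therefore irreducible over $\C$ for almost all pairs. Since almost all two-bridge links are hyperbolic, the last assertion follows.
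\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:AJ}]
By Theorem \ref{thm:main}, almost every two-bridge knot is hyperbolic and has a character variety with exactly two components. These are the line of reducible characters and the curve $\Psi_{p,q}=0$. Apply \cite[Theorem 2]{LT}.
\end{proof}

\section{Galois groups}\label{sec:gal}
In this section $p$ is odd. Let $\mathcal G$ be the Galois group of $\Phi_{p,q}$ over $\Q(t)$, acting on the $(p-1)/2$ roots $z_\zeta$. By acting on the coefficients of power series, each $c\in(\Z/p)^\times$ gives the element $z_\zeta\mapsto z_{\zeta^c}$ of $\mathcal G$. For most $p$, these elements already rule out every system of blocks.

\subsection{Primitivity}
We use the theorems of Dirichlet, Dickman, Hardy--Ramanujan, and Brun--Titchmarsh in their usual forms \cite{MV}.

\begin{proposition}\label{prop:prim}
Outside a set of odd integers $p$ of density zero, the following holds for every admissible $q$: if $\mathcal G$ is transitive, then it is primitive.
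\end{proposition}

\begin{proof}
Suppose that $\mathcal G$ preserves a partition of the roots into blocks of size $h$, with $1<h<(p-1)/2$. Then $2h\mid p-1$. The group $(\Z/p)^\times$ permutes the blocks. The union of an orbit of blocks consists of all $z_\zeta$ for which the order of $\zeta$ lies in some set $\cB$. These sets $\cB$, which we call \emph{classes}, partition the divisors $d>1$ of $p$.

Let $\cB$ correspond to an orbit of $b$ blocks, and let $e$ be the greatest common divisor of $\cB$. Counting roots gives
\begin{equation}\label{eq:class}
\sum_{d\in\cB}\varphi(d)=2hb.
\end{equation}
The $b$ blocks have a common stabilizer in $(\Z/p)^\times$. It contains the kernel of reduction modulo $d$ for every $d\in\cB$, and hence the kernel of reduction modulo $e$. Thus $b\mid\varphi(e)$, and the integer
\begin{equation}\label{eq:U}
U(\cB)=\sum_{d\in\cB}\frac{\varphi(d)}{\varphi(e)}
\end{equation}
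divides $2h$. In particular, $U(\cB)$ is a proper divisor of $p-1$.

Write $p=\ell m$, where $\ell$ is a prime not dividing $m$. Call a class \emph{mixed at $\ell$} if it contains both a multiple of $\ell$ and a divisor of $m$. For such a class, $e\mid m$. Separating the two kinds of terms in \eqref{eq:U}, we get
\begin{equation}\label{eq:AB}
U(\cB)=A(\ell-1)+B,\qquad 1\leq A,B\leq m,
\end{equation}
where the integers $A$ and $B$ are determined by two sets of divisors of $m$. If no class is mixed at $\ell$, we sum \eqref{eq:class} over the classes consisting of divisors of $m$ and find $2h\mid m-1$. In that case
\begin{equation}\label{eq:cong}
m\equiv\ell\equiv1\pmod{2h}.
\end{equation}

We now count the integers $p\leq T$ for which such a partition can exist. Fix a small $\eta>0$ and a large $K$. We discard those $p$ whose largest prime factor $\ell$ is at most $T^\eta$. Their upper density tends to zero with $\eta$, by Dickman's theorem. After discarding $o(T)$ further values, we may assume that $m=p/\ell>1$, that $\ell\nmid m$, and that $m$ has at most $(\log T)^{3/4}$ divisors. The last condition follows from the Hardy--Ramanujan theorem, since $\log2<3/4$. Note that $m\leq T^{1-\eta}$.

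\medskip\noindent\textbf{Case 1.}
Suppose that some class is mixed at $\ell$. The number $U$ in \eqref{eq:AB} divides $m\ell-1$, so it divides
\[
mU-A(m\ell-1)=m(B-A)+A.
\]
If this integer were zero, we would have $m\mid A$, hence $A=m$, $B=m-1$, and $U=p-1$, which is impossible. It is therefore a non-zero integer of size $O(T^2)$, and it has $T^{o(1)}$ divisors. For given $m$, there are at most $4^{(\log T)^{3/4}}=T^{o(1)}$ pairs $(A,B)$. Since $A$, $B$, and $U$ determine $\ell$, this case accounts for at most $T^{1-\eta+o(1)}$ values of $p$.

\medskip\noindent\textbf{Case 2.}
Suppose that no class is mixed at $\ell$ and that $h>K$. Then \eqref{eq:cong} holds. For given $h$, the sum of $1/m$ over the possible $m>1$ is $O((\log T)/h)$. For given $m$ and $h\leq T^{\eta/2}$, the Brun--Titchmarsh inequality bounds the number of primes $\ell\leq T/m$ with $\ell\equiv1\pmod h$ by
\[
\frac{4T}{\eta\,m\,\varphi(h)\log T}.
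\]
For larger $h$, we use the trivial bound $T/(mh)$. The number of $p$ in this case is therefore
\[
\ll\frac T\eta\sum_{h>K}\frac1{h\varphi(h)}+T^{1-\eta/2}\log T.
\]

\medskip\noindent\textbf{Case 3.}
Suppose that $2\leq h\leq K$. Let $\ell'>2K+1$ be any prime dividing $p$ exactly once. By \eqref{eq:AB} and $U(\cB)\leq2h$, no class is mixed at $\ell'$. Hence $\ell'\equiv1\pmod{2h}$. But the sum of the reciprocals of the primes congruent to $-1$ modulo $2h$ diverges. So, outside a set of density zero, $p$ is divisible exactly once by such a prime larger than $2K+1$. As $-1\not\equiv1\pmod{2h}$, this case accounts for $o(T)$ values of $p$.

\medskip
The series $\sum 1/(h\varphi(h))$ converges. We conclude by letting $T\to\infty$, then $K\to\infty$, and then $\eta\to0$.
\end{proof}

\subsection{The alternating group}

\begin{proof}[Proof of Theorem \ref{thm:galois}]
Cameron, Neumann, and Teague \cite{CNT} proved, using the classification of finite simple groups, that for all degrees outside a set of density zero the only primitive permutation groups are the alternating and symmetric groups. We showed in the proof of Theorem \ref{thm:main} that $\Phi_{p,q}$ is irreducible over $\C$ for almost all pairs. By Proposition \ref{prop:prim}, $\mathcal G$ is therefore alternating or symmetric for almost all knots.

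The Galois group over $\C(t)$ is a transitive normal subgroup of $\mathcal G$. For $p\geq11$, it thus contains the alternating group. So does the Galois group over $\C(x)$, which has index at most two in it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:trace}]
We use the following theorem of Dvornicich and Zannier \cite[Corollary 1]{DZ}. Let $P(s,z)$ be a polynomial over the maximal cyclotomic field $\Q^{\rm cyc}$ such that $P(s^k,z)$ is irreducible for all $k\geq1$. Then $P(s,z)$ is irreducible in $\Q^{\rm cyc}[z]$ for all but finitely many roots of unity $s$.

Let $K$ satisfy the conclusion of Theorem \ref{thm:galois}, with $p\geq11$. The extension $\C(s)/\C(t)$ given by $t=2+s^k+s^{-k}$ is Galois with solvable group. Since the alternating group is perfect, $\Phi_{p,q}$ remains irreducible over it. We may thus apply the theorem to $\Phi_{p,q}(2+s+s^{-1},z)$, multiplied by the least power of $s$ that clears denominators. It follows that $\Phi_{p,q}(t_N,z)$ is irreducible over $\Q(t_N)$ for large $N$, where $t_N=4\cos^2(\pi/N)$.

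The holonomy of the orbifold lifts to an irreducible representation of the knot group with $t=t_N$. Its invariant trace field is $\Q(x^2,y^2,xyz)=\Q(t_N,z)$ \cite[Section 3.5]{MR}. Since $[\Q(t_N):\Q]=\varphi(N)/2$, the degree is as stated.
\end{proof}

\section{Torsion functions and $L$-functions}\label{sec:L}
We finally return to the setting of \cite{BTTU}. Once the character variety is irreducible, the acyclicity of the holonomy controls all universal deformations.

\begin{proof}[Proof of Corollary \ref{cor:L}]
By Theorem \ref{thm:main}, we may assume that $\bb(p,q)$ is hyperbolic and that $\Psi_{p,q}$ is irreducible over $\C$. The exterior is aspherical, so its twisted homology is that of $\pi$.

(1) Non-acyclicity is a rank condition on the matrices of the twisted chain complex, and it is invariant under conjugation. Hence the non-acyclic irreducible characters form a Zariski closed subset $Z$ of $X^{\rm irr}$, defined over $\Q$. By Menal-Ferrer and Porti \cite{MFP}, some lift of the holonomy is acyclic. Thus $Z\neq X^{\rm irr}$.

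(2) Let $\mathcal R$ be the power series ring over which $\boldsymbol\rho$ is defined. Since the residual representation is absolutely irreducible, so is $\boldsymbol\rho$ over $\Frac\mathcal R$. The entries of $\boldsymbol\rho(g_1)$ and $\boldsymbol\rho(g_2)$ generate a finitely generated field of characteristic zero, which we embed in $\C$. This gives a point of $X^{\rm irr}$.

At this point, $x$ is transcendental in the case of a knot, and $x,y$ are algebraically independent over $\Q$ in the case of a two-component link. By (1), $\dim Z$ is less than the number of components of the link. As $Z$ is defined over $\Q$, the point does not lie on $Z$. Homology commutes with extension of fields, so
\[
H_1(\pi,\boldsymbol\rho)\otimes_{\mathcal R}\Frac\mathcal R=0.
\]
Thus $H_1(\pi,\boldsymbol\rho)$ is a finitely generated torsion $\mathcal R$-module, and its order $L_{\boldsymbol\rho}$ is non-zero.
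\end{proof}

\begin{remark}
The exceptional set cannot be omitted. The link $W_{2n-1}$ is $\bb(8n,4n-1)$ up to mirror image, and for $n\geq3$ it has a whole component of non-acyclic irreducible characters \cite[Section 4.4]{BTTU}. For these links, $\theta=\frac14-\frac1{16n}$ is very close to a rational number with small denominator. This is the kind of behavior excluded by condition (R3).
\end{remark}

\begin{thebibliography}{KMTT18}

\bibitem[Ben21]{Ben} L.~B\'enard, \emph{Torsion function on character varieties}, Osaka J. Math. \textbf{58} (2021).

\bibitem[BTTU23]{BTTU} L.~B\'enard, R.~Tange, A.~T.~Tran, and J.~Ueki, \emph{Multiplicity of non-acyclic $\SL_2$-representations and $L$-functions of the odd-twisted Whitehead links}, arXiv:2303.15941.

\bibitem[Bur90]{Bur} G.~Burde, \emph{${\rm SU}(2)$-representation spaces for two-bridge knot groups}, Math. Ann. \textbf{288} (1990).

\bibitem[BZ03]{BZ} G.~Burde and H.~Zieschang, \emph{Knots}, 2nd ed., de Gruyter, 2003.

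\bibitem[CNT82]{CNT} P.~J.~Cameron, P.~M.~Neumann, and D.~N.~Teague, \emph{On the degrees of primitive permutation groups}, Math. Z. \textbf{180} (1982).

\bibitem[DZ07]{DZ} R.~Dvornicich and U.~Zannier, \emph{Cyclotomic Diophantine problems (Hilbert irreducibility and invariant sets for polynomial maps)}, Duke Math. J. \textbf{139} (2007).

\bibitem[HK97]{HK} M.~Heusener and E.~Klassen, \emph{Deformations of dihedral representations}, Proc. Amer. Math. Soc. \textbf{125} (1997).

\bibitem[Iwa02]{Iwa} H.~Iwaniec, \emph{Spectral methods of automorphic forms}, 2nd ed., Amer. Math. Soc., 2002.

\bibitem[KMTT18]{KMTT} T.~Kitayama, M.~Morishita, R.~Tange, and Y.~Terashima, \emph{On certain $L$-functions for deformations of knot group representations}, Trans. Amer. Math. Soc. \textbf{370} (2018).

\bibitem[Le93]{Le} T.~T.~Q.~L\^e, \emph{Varieties of representations and their subvarieties of cohomology jumps for knot groups}, Mat. Sb. \textbf{184} (1993).

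\bibitem[LT14]{LTlink} T.~T.~Q.~L\^e and A.~T.~Tran, \emph{The Kauffman bracket skein module of two-bridge links}, Proc. Amer. Math. Soc. \textbf{142} (2014).

\bibitem[LT15]{LT} T.~T.~Q.~L\^e and A.~T.~Tran, \emph{On the AJ conjecture for knots}, with an appendix written jointly with V.~Q.~Huynh, Indiana Univ. Math. J. \textbf{64} (2015); arXiv:1111.5258.

\bibitem[LZ17]{LZ} T.~T.~Q.~L\^e and X.~Zhang, \emph{Character varieties, $A$-polynomials and the AJ conjecture}, Algebr. Geom. Topol. \textbf{17} (2017).

\bibitem[LS12]{LS} D.~Lee and M.~Sakuma, \emph{Epimorphisms between 2-bridge link groups: homotopically trivial simple loops on 2-bridge spheres}, Proc. Lond. Math. Soc. \textbf{104} (2012).

\bibitem[LLS26]{LLS} J.~Li, Y.~Li, and H.-Y.~Sun, \emph{Whitehead doubles and the failure of the AJ conjecture}, arXiv:2611.24826.

\bibitem[MPvL11]{MPvL} M.~L.~Macasieb, K.~L.~Petersen, and R.~M.~van Luijk, \emph{On character varieties of two-bridge knot groups}, Proc. Lond. Math. Soc. \textbf{103} (2011).

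\bibitem[MR03]{MR} C.~Maclachlan and A.~W.~Reid, \emph{The arithmetic of hyperbolic 3-manifolds}, Springer, 2003.

\bibitem[Maz00]{Maz} B.~Mazur, \emph{The theme of $p$-adic variation}, in Mathematics: frontiers and perspectives, Amer. Math. Soc., 2000.

\bibitem[MFP12]{MFP} P.~Menal-Ferrer and J.~Porti, \emph{Twisted cohomology for hyperbolic three manifolds}, Osaka J. Math. \textbf{49} (2012).

\bibitem[Men84]{Men} W.~Menasco, \emph{Closed incompressible surfaces in alternating knot and link complements}, Topology \textbf{23} (1984).

\bibitem[MV07]{MV} H.~L.~Montgomery and R.~C.~Vaughan, \emph{Multiplicative number theory I. Classical theory}, Cambridge Univ. Press, 2007.

\bibitem[Oht94]{Oht} T.~Ohtsuki, \emph{Ideal points and incompressible surfaces in two-bridge knot complements}, J. Math. Soc. Japan \textbf{46} (1994).

\bibitem[ORS08]{ORS} T.~Ohtsuki, R.~Riley, and M.~Sakuma, \emph{Epimorphisms between 2-bridge link groups}, Geom. Topol. Monogr. \textbf{14} (2008).

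\bibitem[PT15]{PT} K.~L.~Petersen and A.~T.~Tran, \emph{Character varieties of double twist links}, Algebr. Geom. Topol. \textbf{15} (2015).

\bibitem[Ril84]{Ril} R.~Riley, \emph{Nonabelian representations of 2-bridge knot groups}, Quart. J. Math. Oxford \textbf{35} (1984).

\bibitem[Ril92]{RilH} R.~Riley, \emph{Algebra for Heckoid groups}, Trans. Amer. Math. Soc. \textbf{334} (1992).

\bibitem[Vee89]{Vee} W.~A.~Veech, \emph{Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards}, Invent. Math. \textbf{97} (1989).

\end{thebibliography}

\end{document}
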